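\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\wrt{\,\mathrm{d}}
\newcommand\e{\mathrm{e}}
\newcommand\BR{\mathbb{R}}
\newcommand\BC{\mathbb{C}}
\newcommand\BZ{\mathbb{Z}}
\newcommand\fra{\mathfrak{a}}
\newcommand\frg{\mathfrak{g}}
\newcommand\frn{\mathfrak{n}}
\newcommand\cT{\mathcal{T}}
\newcommand\One{\mathbf{1}}
\newcommand\OV{\overline}
\newcommand\vep{\varepsilon}
\newcommand\La{\Lambda}
\newcommand\Om{\Omega}

\begin{document}

\title[The sharp Kunze--Stein phenomenon]
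{Weak type estimates for convolutions \\ and the sharp Kunze--Stein phenomenon \\ in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Riesz--Sobolev rearrangement inequality holds, up to a constant, on every noncompact connected semisimple Lie group with finite centre, and we compute the order of magnitude of its extremal side. As a consequence we obtain the sharp endpoint forms of the Kunze--Stein phenomenon in arbitrary rank. In rank one these are theorems of M.~Cowling, S.~Meda and A.G.~Setti and of A.D.~Ionescu.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper determines how large a convolution on a semisimple Lie group can be when only the distribution functions of its factors are known. The answer gives optimal size conditions under which a convolution operator on the group, or on the associated symmetric space, is of weak or strong type $p$. There is no restriction on the rank, and the kernels are not assumed to have any symmetry.

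Let $G$ be a noncompact connected semisimple Lie group with finite centre, $G=KAN$ an Iwasawa decomposition, and $X=G/K$. We write $\fra$ for the Lie algebra of $A$, $\fra^+$ for the positive Weyl chamber, $\rho$ for half the sum of the positive roots with multiplicities, and $x^+$ for the $\OV{\fra^+}$ component of $x$ in the Cartan decomposition. Three integers govern our estimates: the rank $\ell=\dim\fra$, the number $d$ of indivisible positive roots, and the pseudo-dimension $\nu=\ell+2d$ of \cite{CGM}. If $\ell=1$, then $d=1$ and $\nu=3$. Otherwise $d\geq2$.

Our starting point is the work of S.~Meda and M.~Vallarino \cite{MV} on spherical multipliers of weak type $1$. Following J.-O.~Str\"omberg \cite{Str} and J.-Ph.~Anker \cite{A}, they treat the part at infinity of such an operator by means of the size of its kernel alone. Their analysis shows that the direction of $\rho$ and the $\ell-1$ directions transversal to it play different roles. In the first, exponential volume growth yields a weak type estimate without any integrability. In the others it gives no help. Thus a borderline kernel may be of weak type $1$ in rank one and fail to be so in higher rank. They also propose the study of the corresponding weak and strong type $p$ estimates.

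The general problem behind such results is to decide which convolution estimates follow from the size of the kernel. For $p>1$ this is the subject of the Kunze--Stein phenomenon, the inclusion $L^p(G)*L^2(G)\subset L^2(G)$ for $1\leq p<2$. It was discovered by R.A.~Kunze and E.M.~Stein \cite{KS} for $\mathrm{SL}(2,\BR)$ and proved in general by M.~Cowling \cite{C1}. The $K$--bi-invariant case is due to C.~Herz \cite{He}.

When $\ell=1$ the sharp form of the phenomenon is known. Cowling, Meda and A.G.~Setti (see \cite{C3}) proved the Lorentz space inclusions
\begin{equation} \label{f: CMS}
L^{p,u}(G)*L^{p,v}(G)\subset L^{p,w}(G),
\qquad 1<p<2,\quad 1+1/w\leq 1/u+1/v,
\end{equation}
and A.D.~Ionescu \cite{I} obtained the endpoint result
\begin{equation} \label{f: Ionescu}
L^{2,1}(G)*L^{2,1}(G)\subset L^{2,\infty}(G).
\end{equation}
See \cite{V} for the analogue on trees. Both inclusions are false when $\ell\geq2$, and to our knowledge no sharp substitute for (\ref{f: Ionescu}) was known for any simple group of higher rank.

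We solve the underlying extremal problem for every $G$. Set $\La(a)=\log(\e+a)$, and let $0<a_1\leq a_2\leq a_3$. Our main result, Theorem~\ref{t: main}, says that
$$
\sup_{|E_j|=a_j}\ \int_{E_3}\One_{E_1}*\One_{E_2}\wrt x
\asymp a_1a_2\,\frac{\La(D)^{d-1}}{(1+D)^{1/2}},
\qquad\text{where}\quad D=\frac{a_1a_2}{a_3\,\La(a_1)^{\ell-1}}.
$$
The supremum is over all measurable subsets of $G$ with the given Haar measures, and the implied constants depend only on $G$. It is attained, up to a constant, by the \emph{polyhedral balls} $\{x:2\rho(x^+)\leq r\}$. Hence the Riesz--Sobolev inequality holds on $G$, up to a constant, for rearrangement onto these sets. In higher rank they cannot be replaced by Riemannian balls.

It follows that (\ref{f: CMS}) and (\ref{f: Ionescu}) hold in every rank once the norm of the first factor is given a logarithmic weight. The optimal exponents are $(\ell-1)/p'$ and $(\nu-3)/2$ respectively. For $\mathrm{SL}(3,\BR)$, for instance, the endpoint theorem reads $L^{2,1}(\log L)^{5/2}*L^{2,1}\subset L^{2,\infty}$. We also find the optimal distributional bound for arbitrary matrix coefficients of tempered representations, and the optimal lower bound for the measure of a product of two large sets.

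Several ingredients of the proof are classical. The passage from $G$ to $G/N$ is a form of Herz's majorisation principle; Ionescu \cite{I} also works with the measures of horocyclic sections. The use of $L^p$ estimates for intertwining operators in this subject goes back to Cowling and N.~Lohou\'e \cite{C2,C3,L}. The separate treatment of the direction of $\rho$ is modelled on \cite{Str,MV}. Two further devices make the estimates sharp. First, we bound a weak $L^1$ norm along horocycles by applying intertwining operators to the \emph{complex powers} of a single nonnegative function. Integration across the pole of the $\mathbf c$-function then lowers its order from $d$ to $d-1$. Second, we confine the $\ell-1$ transversal variables to cubes of side comparable to $\La(a_1)$, in co-ordinates built from the sets under consideration. No base point is involved, which matters because these sets may be spread over arbitrarily large regions.

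Section~\ref{s: Notation} collects the facts we quote, and Section~\ref{s: Statement} contains the statements. The two devices just described occupy Sections~\ref{s: Weak} and~\ref{s: Horocycle}. Polyhedral balls are studied in Section~\ref{s: Balls}, and the proofs are completed in Section~\ref{s: Proof}.

The letters $C$ and $c$ stand for positive constants whose values may change at each occurrence. They depend only on $G$, except in connection with Corollary~\ref{c: Lorentz} and Remark~\ref{r: Riemannian}, where they may also depend on the exponents.

\section{Notation and background material} \label{s: Notation}

General references for this section are \cite{H,Kn}. Let $\theta$ be the Cartan involution, $M$ the centraliser of $A$ in $K$, $\OV N=\theta N$, $P=MAN$ and $\OV P=\OV NMA$. The simple roots are $\alpha_1,\ldots,\alpha_\ell$, and $\omega(H)=\min_i\alpha_i(H)$. The Iwasawa components of $x$ are defined by $x\in\kappa(x)\exp H(x)\,N$. All sets and functions are Borel, and $|E|$ denotes the measure of $E$.

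The Haar measure of $K$ has mass one. We normalise the Haar measure of $N$ and the left Haar measure $\wrt\bar p$ of $\OV P$ so that
\begin{equation} \label{f: Haar}
\int_Gf(x)\wrt x
=\int_{\OV P}\int_Kf(\bar pk)\wrt k\wrt\bar p
=\int_{\OV P}\int_Nf(\bar pn)\wrt n\wrt\bar p .
\end{equation}
In the co-ordinates $\bar p=\bar nm\exp H$, the measure $\wrt\bar p$ is a multiple of $\e^{2\rho(H)}\wrt\bar n\wrt m\wrt H$. Here $\wrt\bar n$ is the image of $\wrt n$ under $\theta$. The space $Y=G/N$ carries the invariant measure for which $\int_G=\int_Y\int_N$, and for a suitable Lebesgue measure on $\fra$
\begin{equation} \label{f: Y}
\int_YF(y)\wrt y=\int_{\OV P}F(\bar pN)\wrt\bar p
=\int_K\int_\fra F\bigl(k(\exp H)N\bigr)\,\e^{2\rho(H)}\wrt H\wrt k .
\end{equation}
For right $M$--invariant functions $F$ on $K$,
\begin{equation} \label{f: KM}
\int_KF(k)\wrt k=\int_{\OV N}F(\kappa(\bar n))\,\e^{-2\rho(H(\bar n))}\wrt\bar n .
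\end{equation}
In Cartan co-ordinates the Haar measure of $G$ has density proportional to $\delta(H)=\prod_{\alpha>0}\sinh^{m_\alpha}\alpha(H)$.

For $z$ in $\BC$, let $I_z$ be the space of functions $\psi$ on $G$ such that
$$
\psi\bigl(xm(\exp H)\bar n\bigr)=\e^{(1+z)\rho(H)}\,\psi(x)
\qquad\forall m\in M\quad\forall H\in\fra\quad\forall\bar n\in\OV N .
$$
Restriction to $K$ identifies $I_z$ with the space of functions on $K/M$. When $\Re z>0$ and $\psi$ is bounded on $K$, the standard intertwining integral
$$
J_z\psi(x)=\int_N\psi(xn)\wrt n
=\int_{\OV N}\psi(x\kappa(\bar n))\,\e^{-(1+z)\rho(H(\bar n))}\wrt\bar n
$$
converges absolutely, and
\begin{equation} \label{f: homogeneity}
J_z\psi\bigl(x(\exp H)n\bigr)=\e^{(z-1)\rho(H)}\,J_z\psi(x).
\end{equation}
As an operator on functions on $K/M$, $J_z$ commutes with left translations. It multiplies the constants by
$$
\mathbf c_\rho(z)=\int_{\OV N}\e^{-(1+z)\rho(H(\bar n))}\wrt\bar n ,
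$$
the value of Harish-Chandra's $\mathbf c$-function at $-iz\rho$, and its norm on $L^2(K/M)$ is at most $\mathbf c_\rho(\Re z)$.

Part (i) of the next theorem follows from the Gindikin--Karpelevich formula \cite[Ch.~IV, Thm~6.14]{H}. For (ii), see \cite{Sc,KnS} or \cite[Chs~VII, VIII and XIV]{Kn}.

\begin{theorem} \label{t: quoted}
The following hold:
\begin{enumerate}
\item[(i)] $\mathbf c_\rho$ extends meromorphically to $\BC$. In the half plane $\Re z\geq0$ it has no zeros, its only pole is at $0$ and has order $d$, and $|\mathbf c_\rho(z)|^{-1}\leq C(1+|z|)^C$;
\item[(ii)] on each $K$--isotypic subspace of $L^2(K/M)$ the function $z\mapsto\mathbf c_\rho(z)^{-1}J_z$ extends meromorphically to $\BC$. It is regular and unitary on the imaginary axis.
\end{enumerate}
\end{theorem}

We also need the Tauberian theorem of Ikehara and Delange \cite{D}. Suppose that $\mu$ is a positive measure on $[0,\infty)$ whose Laplace transform converges for $\Re s>1$ and extends meromorphically to a neighbourhood of $\Re s\geq1$, with a pole of order $d$ at $1$ and no other pole. Then $t^{1-d}\e^{-t}\mu([0,t])$ has a finite positive limit as $t$ tends to $\infty$. By Theorem~\ref{t: quoted}~(i), this applies to the distribution of the nonnegative function $\rho(H(\bar n))$, and gives
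\begin{equation} \label{f: Delange}
\bigl|\{\bar n\in\OV N:\rho(H(\bar n))\leq t\}\bigr|\sim c\,t^{d-1}\e^t
\qquad\text{as }t\to\infty .
\end{equation}

\section{Statement of the main result} \label{s: Statement}

For nonnegative functions on $G$ we set
$$
\cT(f_1,f_2,f_3)=\int_G(f_1*f_2)\,f_3\wrt x=\int_G\int_Gf_1(x)\,f_2(x')\,f_3(xx')\wrt x\wrt x',
$$
and in this expression we identify sets with their characteristic functions. Since $G$ is unimodular,
\begin{equation} \label{f: symmetry}
\begin{aligned}
\cT(E_1,E_2,E_3)&=\int_{E_1}|xE_2\cap E_3|\wrt x\\
&=\cT(E_2^{-1},E_1^{-1},E_3^{-1})=\cT(E_1^{-1},E_3,E_2).
\end{aligned}
\end{equation}
Thus the three sets may be permuted at will, provided that some of them are inverted.

\begin{definition}
For $r\geq0$, the polyhedral ball of radius $r$ is
$$
\Om_r=\{x\in G:2\rho(x^+)\leq r\}.
$$
If $|E|<\infty$, then $E^\sharp$ denotes the polyhedral ball of measure $|E|$. If $f\geq0$ and the sets $\{f>\lambda\}$, $\lambda>0$, have finite measure, then $f^\sharp=\int_0^\infty\One_{\{f>\lambda\}^\sharp}\wrt\lambda$.
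\end{definition}

\begin{definition}
For positive $a$, $D$, $a_1$, $a_2$ and $a_3$, set $\La(a)=\log(\e+a)$,
$$
\Psi(D)=\frac{\La(D)^{d-1}}{(1+D)^{1/2}}
\qquad\text{and}\qquad
\Theta(a_1,a_2,a_3)=a_1a_2\,\Psi\Bigl(\frac{a_1a_2}{a_3\,\La(a_1)^{\ell-1}}\Bigr).
$$
\end{definition}

The function $\Psi$ is bounded, and its values at comparable points are comparable.

\begin{theorem} \label{t: main}
Let $G$ be a noncompact connected semisimple Lie group with finite centre. There is a constant $C$ for which the following hold:
\begin{enumerate}
\item[(i)] for all subsets $E_1$, $E_2$ and $E_3$ of $G$ of finite positive measure
$$
\cT(E_1,E_2,E_3)\leq C\,\Theta(|E_1|,|E_2|,|E_3|);
$$
\item[(ii)] if $0<r\leq s\leq t$, then
$$
\cT(\Om_r,\Om_s,\Om_t)\geq C^{-1}\,\Theta(|\Om_r|,|\Om_s|,|\Om_t|);
$$
\item[(iii)] for all nonnegative $f_1$, $f_2$ and $f_3$ with level sets of finite measure
$$
\cT(f_1,f_2,f_3)\leq C\,\cT(f_1^\sharp,f_2^\sharp,f_3^\sharp).
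$$
\end{enumerate}
\end{theorem}

By (iii), a convolution inequality between rearrangement invariant Banach function spaces on $G$ needs to be tested only on decreasing functions of $\rho(x^+)$, and for these (i) and (ii) evaluate $\cT$. We record the principal cases. Let $f^*$ be the nonincreasing rearrangement of $|f|$ on $(0,\infty)$. For real $\gamma$ define the Lorentz--Zygmund quasi-norm
$$
\|f\|_{p,u,\gamma}=\Bigl(\int_0^\infty\bigl[a^{1/p}\La(a)^\gamma f^*(a)\bigr]^u\,\frac{\mathrm da}{a}\Bigr)^{1/u},
$$
with a supremum when $u=\infty$. We omit $\gamma$ when it is $0$.

\begin{corollary} \label{c: Lorentz}
Each of the following inequalities holds, for some $C$ and all nonnegative $f$ and $g$ on $G$, if and only if $\gamma$ is in the stated range:
\begin{enumerate}
\item[(i)] $\|f*g\|_{2,\infty}\leq C\,\|f\|_{2,1,\gamma}\,\|g\|_{2,1}$, for $\gamma\geq(\nu-3)/2$;
\item[(ii)] $\|f*g\|_{2}\leq C\,\|f\|_{2,1,\gamma}\,\|g\|_{2}$, for $\gamma\geq(\nu-1)/2$;
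\item[(iii)] $\|f*g\|_{p,w}\leq C\,\|f\|_{p,u,\gamma}\,\|g\|_{p,v}$, for $\gamma\geq(\ell-1)/p'$. Here $1<p<2$, and $u$, $v$, $w$ in $[1,\infty]$ satisfy $1+1/w\leq1/u+1/v$.
\end{enumerate}
\end{corollary}

\begin{corollary} \label{c: further}
The following hold:
\begin{enumerate}
\item[(i)] if $\pi$ is a tempered unitary representation of $G$, $\xi$ and $\eta$ are any unit vectors, and $\phi=\langle\pi(\cdot)\xi,\eta\rangle$, then
$$
\phi^*(a)\leq C\,a^{-1/2}\,\La(a)^{(\nu-1)/2}\qquad\forall a>0.
$$
The exponent $(\nu-1)/2$ cannot be lowered;
\item[(ii)] if $E_1$ and $E_2$ are compact subsets of $G$, then
$$
|E_1E_2|\geq c\,\frac{|E_1|\,|E_2|}{\La\bigl(\min(|E_1|,|E_2|)\bigr)^{\ell-1}} .
$$
The two sides are comparable for all polyhedral balls of radius at least~$1$.
\end{enumerate}
\end{corollary}

Part (i) is the endpoint form of the fact that tempered matrix coefficients are in $L^{2+\vep}(G)$ for all $\vep>0$ \cite{C1,CHH}. Part (ii) may be compared with the Brunn--Minkowski inequality of \cite{JTZ}, whose lower bound is homogeneous of degree one in the measures.

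\begin{remark}
By inversion, the logarithmic weight may be placed on either factor. In particular, if $1<p<2$, then $f\mapsto f*k$ is of weak type $p$ whenever $\|k\|_{p,p',(\ell-1)/p'}$ is finite. The examples that prove sharpness are $K$--bi-invariant, so the exponents in Corollary~\ref{c: Lorentz} are also optimal for invariant operators on $X$.
\end{remark}

\begin{remark} \label{r: Riemannian}
If $\ell\geq2$, then Theorem~\ref{t: main}~(iii) is false for rearrangement onto the Riemannian balls $B_r=\{x:|x^+|\leq r\}$. Indeed, fix $p$ in $(1,2)$. By \cite{He}, the norm of convolution by $\One_{B_r}$ on $L^p(G)$ is the integral over $B_r$ of the spherical function of index $i(2/p-1)\rho$, and this function is $O(\e^{-2\rho(x^+)/p'})$. For $r\geq1$ the norm is therefore at most
$$
C\int_{|H|\leq r}\e^{2\rho(H)/p}\wrt H
\asymp r^{(\ell-1)/2}\,\e^{2|\rho|r/p}
\asymp|B_r|^{1/p}\,\La(|B_r|)^{(\ell-1)/(2p')} .
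$$
The rearrangement inequality would extend this bound to all large sets. But the proof of Corollary~\ref{c: Lorentz}~(iii) shows that polyhedral balls require the exponent $(\ell-1)/p'$.
\end{remark}

\section{Weak type estimates for horocyclic integrals} \label{s: Weak}

In this section and the next we assume that $\ell\geq2$, so that $d\geq2$, and that
$$
3/2\leq p<2,\qquad\vep=2/p-1 .
$$
Thus $0<\vep\leq1/3$ and $1/p'=(1-\vep)/2\geq1/3$. It is essential that no constant depends on $p$.

\begin{lemma} \label{l: intertwining}
If $\Re z=\vep$ and $|\Im z|\leq2$, then for every bounded function $\psi$ on $K/M$
$$
\|J_z\psi\|_{L^{p'}(K)}\leq C\,|z|^{-d}\,\|\psi\|_{L^p(K)} .
$$
\end{lemma}

\begin{proof}
Let $h$ be a nonnegative, central, $K$--finite function on $K$ with integral $1$, and set $R_\zeta\psi=\mathbf c_\rho(\zeta)^{-1}J_\zeta(h*\psi)$. The functions $h*\psi$ lie in a fixed finite sum of isotypic subspaces. By Theorem~\ref{t: quoted}, $R_\zeta$ is holomorphic near the strip $0\leq\Re\zeta\leq1$. Its norm on $L^2$ is at most $1$ when $\Re\zeta=0$, and at most $C(1+|\zeta|)^C(\Re\zeta)^{-d}$ in the rest of the strip.

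Given $\zeta_0$ in the strip, put $b=|\Im\zeta_0|+1$. On the boundary of the rectangle $[0,1]+i[-b,b]$ the norm of $(\zeta^2+b^2)^dR_\zeta$ is at most $Cb^C$, because on the horizontal sides one of the numbers $|\zeta\pm ib|$ equals $\Re\zeta$. Since $|\zeta_0^2+b^2|\geq1$, the maximum principle shows that $R_\zeta$ grows at most polynomially in the whole strip.

If $\Re\zeta=1$, then (\ref{f: KM}) shows that $J_\zeta$ is a contraction from $L^1$ to $L^\infty$. Stein's interpolation theorem, applied to $\e^{\zeta^2}R_\zeta$, now gives
$$
\|h*J_z\psi\|_{L^{p'}(K)}\leq C\,|\mathbf c_\rho(z)|\,\|\psi\|_{L^p(K)}\leq C\,|z|^{-d}\,\|\psi\|_{L^p(K)},
$$
with $C$ independent of $h$ and $p$. To conclude, let $h$ run through an approximate identity.
\end{proof}

The next proposition is the central estimate. Note that the power of $\vep$ is better by one than that in the bound for $J_\vep$.

\begin{proposition} \label{p: weak}
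For every compact subset $E$ of $G$ there is a nonnegative function $v$ on $K$ such that
\begin{equation} \label{f: norm v}
\|v\|_{L^{p'}(K)}\leq C\,\vep^{1-d}\,|E|^{1/p}
\end{equation}
and, for every subset $V$ of $Y$ of finite measure and every point $y=k(\exp H)N$,
\begin{equation} \label{f: weak}
\bigl|\{x\in E:xy\in V\}\bigr|\leq v(k)\,\e^{-2\rho(H)/p'}\,|V|^{1/p'} .
\end{equation}
\end{proposition}

\begin{proof}
Define
$$
u(g)=\int_{\OV P}\One_E(\bar pg^{-1})\wrt\bar p\qquad\forall g\in G .
$$
This function is bounded on $K$. The expression for $\wrt\bar p$ shows that $u$ is in $I_1$, and (\ref{f: Haar}) gives $\int_Ku\wrt k=|E|$. We may assume that $|V|>0$. Write $g=k\exp H$. By (\ref{f: Haar}) and (\ref{f: Y}),
\begin{equation} \label{f: min}
\begin{aligned}
\bigl|\{x\in E:xy\in V\}\bigr|
&=\int_N\int_{\OV P}\One_E(\bar png^{-1})\,\One_V(\bar pN)\wrt\bar p\wrt n\\
&\leq\int_N\min\bigl(u(gn),|V|\bigr)\wrt n .
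\end{aligned}
\end{equation}

There is a bounded function $\beta$ on $[-1,1]$ such that
$$
\e^{-|\sigma|/3}\leq\int_{-1}^1\beta(t)\,\e^{it\sigma}\wrt t\qquad\forall\sigma\in\BR .
$$
Indeed, one may take for the right hand side a large multiple of the convolution of $\e^{-|\cdot|/3}$ with the Fej\'er kernel. Since $1/p$ and $1/p'$ are at least $1/3$, for all positive $a$ and $b$
$$
\min(a,b)\leq a^{1/p}\,b^{1/p'}\,\e^{-|\log(a/b)|/3}
\leq\int_{-1}^1\beta(t)\,a^{1/p+it}\,b^{1/p'-it}\wrt t .
$$
We use this in (\ref{f: min}) with $a=u(gn)$ and $b=|V|$. The function $u^{1/p+it}$, taken to be $0$ where $u$ vanishes, is in $I_{\vep+2it}$ and is bounded on $K$. Hence Fubini's theorem applies, and
$$
\bigl|\{x\in E:xy\in V\}\bigr|
\leq|V|^{1/p'}\,\|\beta\|_\infty\int_{-1}^1\bigl|J_{\vep+2it}\bigl(u^{1/p+it}\bigr)(g)\bigr|\wrt t .
$$
In view of (\ref{f: homogeneity}), this is (\ref{f: weak}) with
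$$
v(k)=\|\beta\|_\infty\int_{-1}^1\bigl|J_{\vep+2it}\bigl(u^{1/p+it}\bigr)(k)\bigr|\wrt t .
$$
The norm of $u^{1/p+it}$ in $L^p(K)$ is $|E|^{1/p}$ for every $t$. By Minkowski's inequality and Lemma~\ref{l: intertwining},
$$
\|v\|_{L^{p'}(K)}\leq C\,|E|^{1/p}\int_{-1}^1|\vep+2it|^{-d}\wrt t\leq C\,\vep^{1-d}\,|E|^{1/p},
$$
because $d\geq2$.
\end{proof}

\section{Estimates on the horocycle space} \label{s: Horocycle}

For $i=1,\ldots,\ell-1$, let $P_i\supset P$ be the maximal parabolic subgroup attached to the simple roots other than $\alpha_i$, and let $\frn_i$ be the Lie algebra of its unipotent radical. Define a character of $P_i$ by $\Delta_i(b)=|\det\Ad(b)|_{\frn_i}|$, and write $\Delta_i(\exp H)=\e^{\chi_i(H)}$. The form $\chi_i$ is nonzero and orthogonal to $\alpha_j$ for $j\neq i$, whereas $\langle\rho,\alpha_\ell\rangle>0$. Therefore
\begin{equation} \label{f: coordinates}
H'=\bigl(\chi_1(H),\ldots,\chi_{\ell-1}(H)\bigr)\qquad\text{and}\qquad t=2\rho(H)
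\end{equation}
are linear co-ordinates on $\fra$.

By a \emph{density on $G/P_i$} we mean a nonnegative function $F$ on $G$ such that $F(xb)=\Delta_i(b)^{-1}F(x)$ for all $b$ in $P_i$. Every nonnegative function on $K/(K\cap P_i)=G/P_i$ extends uniquely to a density. The change of variables formula on $G/P_i$ says that
\begin{equation} \label{f: density}
\int_KF(xk)\wrt k=\int_KF(k)\wrt k\qquad\forall x\in G .
\end{equation}
Densities are right $N$--invariant, so we may regard them as functions on $Y$.

\begin{definition}
A subset $U$ of $Y$ has \emph{width} at most $R$ if for every $k$ in $K$ the set $\{H':k(\exp H)N\in U\}$ is contained in a cube of side $R$ in $\BR^{\ell-1}$, whose centre is a measurable function of $k$.
\end{definition}

\begin{lemma} \label{l: narrow}
Suppose that $E\subset G$ is compact, that $U$ and $V$ are subsets of $Y$ of finite measure, and that $U$ has width at most $R$. Then
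$$
\int_E|xU\cap V|\wrt x\leq C\,\vep^{1-d}\,R^{(\ell-1)/p'}\,|E|^{1/p}\,|U|^{1/p}\,|V|^{1/p'} .
$$
\end{lemma}

\begin{proof}
For every subset $S$ of $\BR$,
$$
\int_S\e^{t/p}\wrt t\leq p\,\Bigl(\int_S\e^t\wrt t\Bigr)^{1/p}.
$$
To see this, substitute $\sigma=\e^t$ and note that $\sigma^{-1/p'}$ is decreasing. Let $U(k,H')\subset\BR$ be the section of $U$ in the co-ordinates (\ref{f: coordinates}). By Fubini's theorem, (\ref{f: weak}) and (\ref{f: Y}),
\begin{align*}
\int_E|xU\cap V|\wrt x
&=\int_U\bigl|\{x\in E:xy\in V\}\bigr|\wrt y\\
&\leq C\,|V|^{1/p'}\int_K\int_{\BR^{\ell-1}}v(k)\int_{U(k,H')}\e^{t/p}\wrt t\wrt H'\wrt k\\
&\leq C\,|V|^{1/p'}\int_K\int_{\BR^{\ell-1}}v(k)\Bigl(\int_{U(k,H')}\e^{t}\wrt t\Bigr)^{1/p}\wrt H'\wrt k .
\end{align*}
For each $k$, the last integrand vanishes when $H'$ is outside a cube of side $R$. By H\"older's inequality, the integral is at most $C\,R^{(\ell-1)/p'}\|v\|_{L^{p'}(K)}|U|^{1/p}$. Now use (\ref{f: norm v}).
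\end{proof}

Next we show that any pair of sets can be cut into pieces of small width, in a way that every element of $G$ respects up to an exponentially small error.

\begin{lemma} \label{l: cut}
Suppose that $R>0$ and that $U$ and $V$ are subsets of $Y$ of finite positive measure. There are disjoint subsets $U_j$ of $U$ of width at most $R$, and subsets $V_j$ of $V$, indexed by $\BZ^{\ell-1}$, such that $\sum_j|V_j|\leq4^{\ell-1}|V|$ and
$$
|xU\cap V|\leq\sum_j|xU_j\cap V_j|+2(\ell-1)\,\e^{-R/3}\,|U|^{1/p}\,|V|^{1/p'}
\qquad\forall x\in G .
$$
\end{lemma}

\begin{proof}
By (\ref{f: Y}), the image of the probability measure $|U|^{-1}\One_U\wrt y$ under the projection $Y\to G/P_i$ is absolutely continuous. Hence there is a finite valued density $F_i$ on $G/P_i$ such that
$$
\frac1{|U|}\int_U\phi(y)\wrt y=\int_K\phi(k)\,F_i(k)\wrt k
$$
for every nonnegative right $P_i$--invariant function $\phi$. In particular, $F_i>0$ almost everywhere on $U$. Define $\widetilde F_i$ in the same way, starting from $V$. After removing null sets, we may assume that all the $F_i$ are positive on $U$ and all the $\widetilde F_i$ are positive on $V$.

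Fix $x$ in $G$. The quotient $\widetilde F_i(xy)/F_i(y)$, set equal to $0$ where $F_i$ vanishes, is right $P_i$--invariant. By (\ref{f: density}),
$$
\frac1{|U|}\int_U\frac{\widetilde F_i(xy)}{F_i(y)}\wrt y\leq\int_K\widetilde F_i(xk)\wrt k=1 .
$$
So the subset of $U\cap x^{-1}V$ where the quotient exceeds $\e^R$ has measure at most $\min(\e^{-R}|U|,|V|)$. Exchange $U$ with $V$ and $x$ with $x^{-1}$. Since the measure on $Y$ is invariant, the subset of $U\cap x^{-1}V$ where the quotient is less than $\e^{-R}$ has measure at most $\min(|U|,\e^{-R}|V|)$. Each of these minima is at most $\e^{-R/3}|U|^{1/p}|V|^{1/p'}$.

Define $h:U\to\BR^{\ell-1}$ and $\widetilde h:V\to\BR^{\ell-1}$ by $h_i=-\log F_i$ and $\widetilde h_i=-\log\widetilde F_i$, and set
\begin{align*}
U_j&=\bigl\{y\in U:R^{-1}h(y)\in j+[0,1)^{\ell-1}\bigr\},\\
V_j&=\bigl\{y\in V:R^{-1}\widetilde h(y)\in j+[-1,2]^{\ell-1}\bigr\}.
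\end{align*}
Since $h_i\bigl(k(\exp H)N\bigr)=\chi_i(H)-\log F_i(k)$, each $U_j$ has width at most $R$. No point is in more than $4^{\ell-1}$ of the sets $V_j$. Finally, suppose that $y$ is in $U_j\cap x^{-1}V$ and avoids the $2(\ell-1)$ exceptional sets above. Then $|\widetilde h_i(xy)-h_i(y)|\leq R$ for all $i$, so $xy$ is in $V_j$. The required inequality follows.
\end{proof}

\begin{proposition} \label{p: Y}
If $E\subset G$ and $U,V\subset Y$ have finite measure, then
$$
\int_E|xU\cap V|\wrt x\leq C\,\vep^{1-d}\,\La(|E|)^{(\ell-1)/p'}\,|E|^{1/p}\,|U|^{1/p}\,|V|^{1/p'} .
$$
\end{proposition}

\begin{proof}
We may assume that $U$ and $V$ have positive measure and, by inner regularity, that $E$ is compact. Apply Lemma~\ref{l: cut} with $R=3\La(|E|)$, and integrate over $E$. The error term has the required size, because
$$
|E|\,\e^{-R/3}=\frac{|E|}{\e+|E|}\leq|E|^{1/p}.
$$
To the other terms we apply Lemma~\ref{l: narrow}, and then H\"older's inequality in the form $\sum_j|U_j|^{1/p}|V_j|^{1/p'}\leq C\,|U|^{1/p}|V|^{1/p'}$.
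\end{proof}

\section{Estimates for polyhedral balls} \label{s: Balls}

From now on the rank is arbitrary. Integration in Cartan co-ordinates gives
\begin{equation} \label{f: volume}
|\Om_r|\asymp
\begin{cases}
r^{\dim X}&\text{if $0<r\leq1$}\\
r^{\ell-1}\,\e^r&\text{if $r\geq1$.}
\end{cases}
\end{equation}
Moreover, there is $c_0$ in $(0,1]$ such that the sets $\Om_r'=\{x\in\Om_r:\omega(x^+)\geq c_0r\}$ satisfy
\begin{equation} \label{f: regular part}
|\Om_r'|\geq c\,r^{\ell-1}\,\e^r\qquad\forall r\geq1 .
\end{equation}
Indeed, fix a closed cone in $\fra^+\cup\{0\}$ with nonempty interior. The part of it where $r-1/2\leq2\rho(H)\leq r$ has Lebesgue measure comparable to $r^{\ell-1}$. On this part $\omega(H)\geq c_0r$ for a suitable $c_0$, and $\delta(H)\asymp\e^r$.

Give the Lie algebra $\frg$ of $G$ the inner product defined by the Killing form and $\theta$. Let $\tau$ be the exterior power of $\Ad$ of degree $\dim N$, let $v_0$ be a unit vector in the top exterior power of the Lie algebra of $N$, and let $\Pi$ be the orthogonal projection onto $\BR v_0$. The operators $\tau(k)$, $k\in K$, are orthogonal, and the operators $\tau(\exp H)$ are symmetric. The vector $v_0$ is fixed by $N$ and spans the weight space of $2\rho$. Every other weight is obtained from $2\rho$ by subtracting a nonempty sum of positive roots. Therefore $\|\tau(x)\|=\e^{2\rho(x^+)}$, and
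\begin{equation} \label{f: projection}
\bigl\|\e^{-2\rho(H)}\tau(\exp H)-\Pi\bigr\|\leq\e^{-\omega(H)}\qquad\forall H\in\OV{\fra^+} .
\end{equation}
In particular, $\Om_r\Om_s\subset\Om_{r+s}$. Also $\Om_r^{-1}=\Om_r$, since the longest element of the Weyl group maps $\rho$ to $-\rho$. By (\ref{f: symmetry}), the function
$$
T(r,s,t)=\cT(\Om_r,\Om_s,\Om_t)
$$
is symmetric in its three variables.

\begin{lemma} \label{l: balls}
The following hold:
\begin{enumerate}
\item[(i)] if $1\leq r\leq s$ and $0\leq m\leq c_0r-2$, then
$$
T(r,s,r+s-m)\geq c\,(rs)^{\ell-1}\,\e^{r+s-m/2}\,(1+m)^{d-1};
$$
\item[(ii)] $T(r+b,s+b,t)\geq\e^b\,T(r,s,t)$ for all $r,s,t>0$ and $b\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
To prove (i), consider the right $M$--invariant function $q(k)=|\langle\tau(k)v_0,v_0\rangle|$ on $K$. For $\bar n$ in $\OV N$ we have $\langle\tau(\bar n)v_0,v_0\rangle=1$, whence $q(\kappa(\bar n))=\e^{-2\rho(H(\bar n))}$. Let $K_m=\{k\in K:q(k)\leq\e^{-m-2}\}$. By (\ref{f: KM}),
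$$
|K_m|\geq\e^{-m-4}\,\bigl|\{\bar n:m/2+1<\rho(H(\bar n))\leq m/2+2\}\bigr| .
$$
Hence, by (\ref{f: Delange}),
\begin{equation} \label{f: sublevel}
|K_m|\geq c\,\e^{-m/2}\,(1+m)^{d-1}
\end{equation}
for large $m$. As $|K_m|$ is nonincreasing, this holds for all $m\geq0$.

Suppose that $H_1$ and $H_2$ are the Cartan components of points of $\Om_r'$ and $\Om_s'$, so that $\omega(H_1)$ and $\omega(H_2)$ are at least $m+2$. If $k$ is in $K_m$, then (\ref{f: projection}) gives
$$
\bigl\|\tau\bigl((\exp H_1)\,k\exp H_2\bigr)\bigr\|
\leq\e^{r+s}\bigl(q(k)+\e^{-\omega(H_1)}+\e^{-\omega(H_2)}\bigr)\leq\e^{r+s-m}.
$$
All the sets involved are $K$--bi-invariant, and so
$$
T(r,s,r+s-m)\geq\int_{\Om_r'}\int_{\Om_s'}\int_K\One_{\Om_{r+s-m}}(xkx')\wrt k\wrt x'\wrt x
\geq|\Om_r'|\,|\Om_s'|\,|K_m| .
$$
Now (i) follows from (\ref{f: regular part}) and (\ref{f: sublevel}).

For (ii) it suffices, by symmetry, to show that $T(r,s+b,t+b)\geq\e^b\,T(r,s,t)$. Up to a fixed constant factor,
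$$
T(r,s,t)=\int_{\Om_r}\int_K\int_{\{H\in\fra^+:\,2\rho(H)\leq s\}}\One_{\Om_t}(xk\exp H)\,\delta(H)\wrt H\wrt k\wrt x .
$$
Choose $H_0$ in $\OV{\fra^+}$ with $2\rho(H_0)=b$. If $xk\exp H$ is in $\Om_t$, then $xk\exp(H+H_0)$ is in $\Om_{t+b}$. Furthermore $\delta(H+H_0)\geq\e^b\,\delta(H)$, because $\sinh(\sigma+\sigma')\geq\e^{\sigma'}\sinh\sigma$ for $\sigma,\sigma'\geq0$. Translation by $H_0$ in the inner integral completes the proof.
\end{proof}

\section{Proof of the main result} \label{s: Proof}

\begin{proof}[Proof of Theorem~\ref{t: main}]
\emph{Step I: the upper bound.}
Write $a_j=|E_j|$ and $D=a_1a_2/\bigl(a_3\La(a_1)^{\ell-1}\bigr)$. When $D\leq1$, part (i) follows from the trivial bound $\cT(E_1,E_2,E_3)\leq a_1a_2$. Assume that $D>1$. If $\ell=1$, then (i) amounts to the bound $C(a_1a_2a_3)^{1/2}$, which is Ionescu's theorem (\ref{f: Ionescu}).

Let $\ell\geq2$. Define functions on $Y$ by $\phi_j(xN)=\int_N\One_{E_j}(xn)\wrt n$, and set $U_\lambda=\{\phi_2>\lambda\}$ and $V_\lambda=\{\phi_3>\lambda\}$. Then $\int_0^\infty|U_\lambda|\wrt\lambda=a_2$ and $\int_0^\infty|V_\lambda|\wrt\lambda=a_3$. By integrating first along the cosets of $N$, we see that
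$$
|xE_2\cap E_3|\leq\int_Y\min\bigl(\phi_2(x^{-1}y),\phi_3(y)\bigr)\wrt y=\int_0^\infty|xU_\lambda\cap V_\lambda|\wrt\lambda .
$$
We integrate over $E_1$, apply Proposition~\ref{p: Y}, and use H\"older's inequality in $\lambda$. For every $\vep$ in $(0,1/3]$, with $1/p=(1+\vep)/2$, we obtain
\begin{align*}
\cT(E_1,E_2,E_3)
&\leq C\,\vep^{1-d}\,(a_1a_2)^{1/p}\,\bigl(a_3\La(a_1)^{\ell-1}\bigr)^{1/p'}\\
&=C\,\vep^{1-d}\,a_1a_2\,D^{(\vep-1)/2}.
\end{align*}
Take $\vep=1/(3\La(D))$. Then $D^{\vep/2}\leq\e^{1/6}$, and (i) follows.

\emph{Step II: the lower bound.}
Let $0<r\leq s\leq t$. If $t\geq r+s$, then $T(r,s,t)=|\Om_r|\,|\Om_s|$. If $r\leq8/c_0$, then (\ref{f: volume}) gives
$$
T(r,s,t)\geq|\Om_{r/2}|\,|\Om_{s-r/2}|\geq c\,|\Om_r|\,|\Om_s| .
$$
In both cases (ii) holds, because $\Psi$ is bounded.

In the remaining case $r>8/c_0$, and $m=r+s-t$ is in $(0,r]$. Put
$$
m'=\min(m,c_0r/4)\qquad\text{and}\qquad b=(m-m')/2 .
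$$
Then $0\leq b\leq r/2$, $c_0m/4\leq m'\leq c_0(r-b)-2$, and $t=(r-b)+(s-b)-m'$. By Lemma~\ref{l: balls},
\begin{align*}
T(r,s,t)&\geq\e^b\,T(r-b,s-b,t)\\
&\geq c\,(rs)^{\ell-1}\,\e^{r+s-b-m'/2}\,(1+m')^{d-1}\\
&\geq c\,|\Om_r|\,|\Om_s|\,\e^{-m/2}\,(1+m)^{d-1}.
\end{align*}
On the other hand $s\leq t\leq2s$ and $\La(|\Om_r|)\asymp r$, so (\ref{f: volume}) shows that
$$
\frac{|\Om_r|\,|\Om_s|}{|\Om_t|\,\La(|\Om_r|)^{\ell-1}}\asymp\e^m .
$$
This proves (ii).

\emph{Step III: rearrangement.}
We claim that $\cT(E_1,E_2,E_3)\leq C\,\cT(E_1^\sharp,E_2^\sharp,E_3^\sharp)$ for all sets of finite measure. By (\ref{f: symmetry}) we may assume that $0<|E_1|\leq|E_2|\leq|E_3|$, and then the claim follows from (i) and (ii). To obtain (iii), apply it to the sets $\{f_j>\lambda_j\}$ and integrate in $\lambda_1$, $\lambda_2$ and $\lambda_3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c: Lorentz}]
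\emph{Sufficiency.}
It is enough to consider the least value of $\gamma$ in each case and, in (iii), to assume that $1+1/w=1/u+1/v$. By the duality of Lorentz spaces, we have to estimate $\cT(f,g,h)$ for nonnegative $h$ in $L^{2,1}$, $L^2$ and $L^{p',w'}$ respectively.

Choose sets $E_i\supset\{f>f^*(2^i)\}$ of measure $2^i$, for $i$ in $\BZ$. Then $f\leq\sum_if^*(2^{i-1})\One_{E_i}$ almost everywhere. Choose $E_j'$ and $E_k''$ similarly for $g$ and $h$. With $p=2$ in cases (i) and (ii), set
$$
x_i=2^{i/p}\La(2^i)^\gamma f^*(2^{i-1}),\qquad
y_j=2^{j/p}g^*(2^{j-1}),\qquad
z_k=2^{k/p'}h^*(2^{k-1}).
$$
The $u$-norm of $(x_i)$ is comparable to $\|f\|_{p,u,\gamma}$, and likewise for the other two sequences. We have
$$
\cT(f,g,h)\leq\sum_{i,j,k}x_i\,y_j\,z_k\,W_{ijk},
\qquad\text{where}\quad
W_{ijk}=\frac{\cT(E_i,E_j',E_k'')}{2^{(i+j)/p+k/p'}\La(2^i)^\gamma}.
$$

If $a_1\leq a_2\leq a_3$, then $D\leq a_1$, so that
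$$
\Theta(a_1,a_2,a_3)\leq(a_1a_2a_3)^{1/2}\La(a_1)^{(\ell-1)/2+d-1}
=(a_1a_2a_3)^{1/2}\La(a_1)^{(\nu-3)/2}.
$$
By Theorem~\ref{t: main}~(i) and (\ref{f: symmetry}), in case (i) the numbers $W_{ijk}$ are bounded. This settles (i).

In case (ii) we also use the bound $\cT(E_i,E_j',E_k'')\leq2^i\min(2^j,2^k)$, and find that
$$
W_{ijk}\leq C\min\bigl(\La(2^i)^{-1},\,2^{(i-|j-k|)/2}\bigr).
$$
We use the first bound when $|j-k|\leq\max(i,0)$, and the second otherwise. It follows that $\sum_jW_{ijk}$ and $\sum_kW_{ijk}$ are uniformly bounded. Schur's test for each $i$, followed by summation in $i$, settles (ii).

In case (iii), Theorem~\ref{t: main}~(i) gives $W_{ijk}\leq C\,D^{1/p'}\Psi(D)$, with $D=2^{i+j-k}\La(2^i)^{1-\ell}$. Since $0<1/p'<1/2$, this is at most $C\min(D,1/D)^c$. Therefore
$$
W_{ijk}\leq C\,2^{-c|\sigma(i)+j-k|},
\qquad\text{where}\quad\sigma(i)=\bigl\lfloor i-(\ell-1)\log_2\La(2^i)\bigr\rfloor .
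$$
The map $\sigma:\BZ\to\BZ$ has bounded multiplicity, so the sequence $\bigl(\sum_{\sigma(i)=n}x_i\bigr)_n$ has $u$-norm at most $C\|f\|_{p,u,\gamma}$. Young's inequality on $\BZ$ now settles (iii).

\emph{Necessity.}
Note that $\|\One_E\|_{p,u,\gamma}\asymp|E|^{1/p}\La(|E|)^\gamma$. Let $n$ be a large integer, and let $Q_j$ be the polyhedral ball of measure $2^j$. For three measures in $[2^{2n},2^{3n}]$, taken in increasing order, $\La(D)\asymp n$. Thus Theorem~\ref{t: main}~(ii) gives
$$
\cT(Q_i,Q_j,Q_k)\geq c\,2^{(i+j+k)/2}\,n^{(\nu-3)/2}\qquad\forall i,j,k\in[2n,3n].
$$
Hence (i) forces $\gamma\geq(\nu-3)/2$. Next, the function $g=\sum_{j=2n}^{3n}2^{-j/2}\One_{Q_j}$ satisfies $\|g\|_2^2\asymp n$, and therefore
\begin{equation} \label{f: example}
\cT(Q_{2n},g,g)\geq c\,|Q_{2n}|^{1/2}\,n^{(\nu-1)/2}\,\|g\|_2^2 .
\end{equation}
Hence (ii) forces $\gamma\geq(\nu-1)/2$. Finally, $T(r,r,2r)=|\Om_r|^2$, and $|\Om_{2r}|\asymp r^{1-\ell}|\Om_r|^2$ for large $r$. Thus (iii) implies that
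$$
|\Om_r|^2\leq C\,r^\gamma\,|\Om_r|^{2/p}\,|\Om_{2r}|^{1/p'}\leq C\,r^{\gamma-(\ell-1)/p'}\,|\Om_r|^2,
$$
which forces $\gamma\geq(\ell-1)/p'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c: further}]
Let $E$ have measure $a$, and choose $f$ such that $|f|=\One_E$ and $f\phi=|\phi|\One_E$. Since $\pi$ is weakly contained in the regular representation, $\|\pi(f)\|$ is at most the norm of convolution by $\One_E$ on $L^2(G)$. By Corollary~\ref{c: Lorentz}~(ii),
$$
\int_E|\phi|\wrt x=\langle\pi(f)\xi,\eta\rangle\leq C\,a^{1/2}\La(a)^{(\nu-1)/2}.
$$
The supremum of the left hand side over all such $E$ is at least $a\,\phi^*(a)$, which proves the estimate in (i). The same estimate with a smaller exponent, applied to the regular representation and integrated over $(0,|Q_{2n}|)$, would contradict (\ref{f: example}).

To prove (ii) we may assume, by inversion, that $0<|E_1|\leq|E_2|$. Take $E_3=E_1E_2$. Then $\cT(E_1,E_2,E_3)=|E_1|\,|E_2|$, so Theorem~\ref{t: main}~(i) gives $\Psi(D)\geq c$. Hence $D\leq C$, which is the asserted inequality. The reverse inequality for polyhedral balls follows from $\Om_r\Om_s\subset\Om_{r+s}$ and (\ref{f: volume}).
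\end{proof}

\end{document}
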